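\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Expl}[Thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\osc}{\operatorname{osc}}

\title{Ball Intersections and Absolute Lipschitz Retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete, separable, $4$-hyperconvex metric space is an absolute $13$-Lipschitz retract. This extends a theorem of Lindenstrauss from separable $C(K)$-spaces to all separable preduals of $L_1$, and it also applies to the Urysohn space.

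In the opposite direction, we construct a separable $\cL_\infty$-space which is not an absolute Lipschitz retract. Thus Lindenstrauss' problem on Lipschitz retractions from the bidual has a positive answer for separable preduals of $L_1$ and a negative one for separable $\cL_\infty$-spaces.
\end{abstract}

\maketitle

\section{Introduction}

Absolute Lipschitz retracts are the spaces into which Lipschitz maps can always be extended. They appear in metric geometry \cite{AroP}, in the nonlinear theory of Banach spaces \cite{BenL,Kal3} and in the study of Lipschitz-free spaces \cite{DutF}. Extension without loss in the constant is governed by the intersection pattern of arbitrary families of balls \cite{AroP}. We show that for separable spaces a condition on four balls is enough, if a bounded loss is allowed.

The first part of this work is motivated by a problem of Lindenstrauss. In \cite{Lin2} he proved that $C(K)$ is an absolute Lipschitz retract for every compact metric space $K$; the optimal constant $2$ is due to Kalton \cite{Kal1}. Lindenstrauss also found a necessary condition: a Banach space which is an absolute Lipschitz retract has an injective bidual. Equivalently, it is an \emph{$\cL_\infty$-space} \cite{LinR}, that is, for some $\lambda$, each finite dimensional subspace lies in a subspace that is $\lambda$-isomorphic to some $\ell_\infty^n$. He asked whether every Banach space is a Lipschitz retract of its bidual, see also \cite{BenL,Kal3}. For $\cL_\infty$-spaces, this is the question whether the necessary condition is sufficient.

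Kalton \cite{Kal4} gave a non-separable counterexample. For separable $\cL_\infty$-spaces the question has, to our knowledge, remained open. This is so even for \emph{preduals of $L_1$}, the spaces whose dual is isometric to some $L_1(\mu)$, such as the Gurarii space or the space of continuous affine functions on a metrizable Choquet simplex.

Metric spaces are non-empty, balls $B(x,r)$ are closed, and Banach spaces are real unless stated otherwise. We call a family of balls $\{B(x_i,r_i)\}_i$ \emph{compatible} if $d(x_i,x_j)\le r_i+r_j$ for all $i,j$. A metric space $X$ is
\begin{itemize}
\item \emph{$n$-hyperconvex} if any compatible family of $n$ balls has a common point;
\item \emph{countably hyperconvex} if the same holds for countable families;
\item an \emph{absolute $\lambda$-Lipschitz retract} if every metric space containing $X$ admits a $\lambda$-Lipschitz retraction onto $X$.
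\end{itemize}
Embedding $X$ into $\ell_\infty(X)$, one sees that the last property is equivalent to the following: every $1$-Lipschitz map from a subset of a metric space into $X$ has a $\lambda$-Lipschitz extension to the whole space.

\begin{Thm}\label{Thm:Main}
Every complete, separable, $4$-hyperconvex metric space is an absolute $13$-Lipschitz retract.
\end{Thm}

Earlier extension theorems for this class of targets concern compact maps \cite{Lin1,EspL}. Four balls cannot be replaced by three, because $\ell_1$ is $3$-hyperconvex and is not an $\cL_\infty$-space. Separability cannot be dropped either, see Example~\ref{Expl:Nonseparable}.

A Banach space is $4$-hyperconvex exactly when it is a predual of $L_1$ \cite{Lin1}. This gives the real case of the next result.

\begin{Thm}\label{Thm:Preduals}
Every separable, real or complex predual of $L_1$ is an absolute Lipschitz retract, and in particular a Lipschitz retract of its bidual. One can take the constant $13$ in the real case and $17$ in the complex case.
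\end{Thm}

This cannot be deduced from the case of $C(K)$ by a linear projection, since some isometric preduals of $\ell_1$ are not isomorphic to a complemented subspace of any $C(K)$ \cite{BenL2}. Theorem~\ref{Thm:Main} also identifies the Holmes space \cite{FonW}, which is the Lipschitz-free space $\cF(\U)$ over the Urysohn space $\U$.

\begin{Cor}\label{Cor:Free}
Let $X$ be the Urysohn space or a separable, infinite dimensional predual of $L_1$. Then $X$ is an absolute Lipschitz retract and $\cF(X)$ is isomorphic to $\cF(c_0)$.
\end{Cor}

For $X=C(K)$, the isomorphism is a theorem of Dutrieux and Ferenczi \cite{DutF}.

Our starting point is the work of Miesch and Pav\'on \cite{MieP}. They pass from four balls to finitely many by treating an intersection of balls as an externally hyperconvex set, which can then be intersected with further balls. We let such sets play the role of points. The new step is to assign to each point $y$ of an ambient space a \emph{finite} intersection of balls in $X$, in a Lipschitz way. We use infinitely many balls and enlarge their radii so that, for $y\notin X$, all but finitely many become redundant. A Lipschitz selection then yields the retraction.

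The second part of this work shows that Theorem~\ref{Thm:Preduals} has no isomorphic counterpart.

\begin{Thm}\label{Thm:Counter}
There is a separable $\cL_\infty$-space which is not an absolute Lipschitz retract, and hence is not a Lipschitz retract of its bidual.
\end{Thm}

The space comes from the construction of Bourgain and Pisier \cite{BouP}, which Castillo, Moreno and Su\'arez \cite{CasMS} used to obstruct the extension of \emph{linear} operators from subspaces of $c_0$. To obstruct Lipschitz extensions, we prove that a quotient of this space satisfies a concentration inequality on Kalton's interlacing graphs \cite{Kal2}. As in \cite{MieP}, we get there by a step which multiplies a defect by a factor less than one. Our example has $\lambda=15$. We do not know what happens for $\lambda$ close to $1$, nor do we know the best constant in Theorem~\ref{Thm:Main}.

Finally, the appendix contains an uncountable version of Theorem~\ref{Thm:Main}. It shows that $\ell_\infty/c_0$ is an absolute Lipschitz retract under the continuum hypothesis.

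\section{Lipschitz selections}\label{Sec:Selections}

In this section we show that a point can be selected from every finite intersection of balls in a $1$-Lipschitz way. We rely on the following results.

\begin{Thm}\label{Thm:MP}\cite[Theorem~1.2, Corollary~2.8]{MieP}
\begin{enumerate}[(i)]
\item A complete, $4$-hyperconvex metric space is $n$-hyperconvex for every $n$.
\item The completion of a $4$-hyperconvex metric space is $4$-hyperconvex.
\end{enumerate}
\end{Thm}

For the rest of this section and in the next one, $X$ is complete, separable and $4$-hyperconvex, and $(a_n)_{n\ge1}$ is a dense sequence in $X$. Let $\cB(X)$ be the collection of all intersections of finite, non-empty, compatible families of balls. Its members are closed, bounded and, by Theorem~\ref{Thm:MP}(i), non-empty. It contains all singletons. We equip $\cB(X)$ with the Hausdorff distance $d_H$.

The second part of the following lemma says that the members of $\cB(X)$ are externally $m$-hyperconvex for all $m$, in the terminology of \cite{MieP}.

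\begin{Lem}\label{Lem:External}
Let $A=\bigcap_{i=1}^n B(x_i,r_i)\in\cB(X)$.
\begin{enumerate}[(i)]
\item If $x\in X$, $t\ge0$ and $d(x,x_i)\le r_i+t$ for all $i$, then $d(x,A)\le t$.
\item If $\{B(z_j,s_j)\}_{j=1}^m$ is compatible and $d(z_j,A)\le s_j$ for all $j$, then these balls have a common point in $A$.
\end{enumerate}
\end{Lem}

\begin{proof}
In (i), the balls $B(x_i,r_i)$ together with $B(x,t)$ form a compatible family. In (ii), we have $d(z_j,x_i)\le d(z_j,A)+r_i\le s_j+r_i$, so all $n+m$ balls form a compatible family. In both cases Theorem~\ref{Thm:MP}(i) applies.
\end{proof}

\begin{Lem}\label{Lem:Separable}
The space $\cB(X)$ is separable.
\end{Lem}

\begin{proof}
Let $A=\bigcap_{i=1}^n B(x_i,r_i)\in\cB(X)$ and $\eps>0$. Choose terms $x_i'$ of the dense sequence with $d(x_i,x_i')\le\eps$ and rational numbers $r_i'\in[r_i+\eps,r_i+2\eps]$. The set $A':=\bigcap_i B(x_i',r_i')$ satisfies
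\[
A\subset A'\subset\bigcap_{i=1}^n B(x_i,r_i+3\eps).
\]
Hence $A'\in\cB(X)$, and $d_H(A,A')\le3\eps$ by Lemma~\ref{Lem:External}(i). There are only countably many sets of the form $A'$.
\end{proof}

The next statement is a countable version of the selection theorems for hyperconvex spaces in \cite{Sin,KKM}, and it is proved in the same way.

\begin{Prop}\label{Prop:Selection}
There is a $1$-Lipschitz map $s\colon\cB(X)\to X$ with $s(A)\in A$ for all $A\in\cB(X)$.
\end{Prop}

\begin{proof}
Let $(A_j)_j$ be dense in $\cB(X)$. We choose points $z_j\in A_j$ inductively such that $d(z_i,z_j)\le d_H(A_i,A_j)$. Suppose that $z_1,\dots,z_{j-1}$ are given and put $s_i:=d_H(A_i,A_j)$. For $i,l<j$ we have
\[
d(z_i,z_l)\le d_H(A_i,A_l)\le s_i+s_l \quad\text{and}\quad d(z_i,A_j)\le s_i.
\]
By Lemma~\ref{Lem:External}(ii), there is some $z_j\in A_j\cap\bigcap_{i<j}B(z_i,s_i)$.

As $X$ is complete, the map $A_j\mapsto z_j$ extends to a $1$-Lipschitz map $s$ on $\cB(X)$. We have $d(s(A),A)\le 2d_H(A,A_j)$ for every $j$. Since $A$ is closed, it follows that $s(A)\in A$.
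\end{proof}

\section{Retracts}\label{Sec:Retracts}

We now prove Theorem~\ref{Thm:Main}. Let $Y$ be any metric space containing $X$. For $y\in Y$, put
\[
\delta(y):=d(y,X)\quad\text{and}\quad \delta_n(y):=\inf_{i<n}d(y,a_i),
\]
where $\delta_1(y)=\infty$. Then $\delta_n(y)$ decreases to $\delta(y)$. Define
\begin{equation}\label{Eq:Radii}
r_n(y):=d(y,a_n)+4\max\{0,\,2\delta(y)-\delta_n(y)\}
\end{equation}
and
\[
\Phi(y):=\bigcap_{n\ge1}B(a_n,r_n(y))\subset X,
\]
the balls being taken in $X$. These balls are compatible, since $r_n(y)\ge d(y,a_n)$. Moreover, each function $r_n$ is Lipschitz with constant $1+4(2+1)=13$.

\begin{Lem}\label{Lem:Finite}
If $y\in X$, then $\Phi(y)=\{y\}$. If $y\notin X$, then there is some $N$ with $\Phi(y)=\bigcap_{n\le N}B(a_n,r_n(y))$. In both cases, $\Phi(y)\in\cB(X)$.
\end{Lem}

\begin{proof}
For $y\in X$ we have $r_n(y)=d(y,a_n)$, and the claim follows from the density of $(a_n)_n$.

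Let $y\notin X$. Since $X$ is complete, $\delta(y)>0$. Let $m$ be the first index with $d(y,a_m)<2\delta(y)$. Then $\delta_m(y)\ge2\delta(y)$ and therefore
\[
r_m(y)=d(y,a_m).
\]
As $n\to\infty$, the second summand in \eqref{Eq:Radii} tends to $4\delta(y)$, which is larger than $2d(y,a_m)$. So there is some $N\ge m$ with
\[
r_n(y)\ge d(y,a_n)+2d(y,a_m)\quad\text{for all } n>N.
\]
For these $n$ and all $x\in B(a_m,r_m(y))$, we get
\[
d(x,a_n)\le d(x,a_m)+d(a_m,y)+d(y,a_n)\le r_n(y).
\]
Thus every ball with index $n>N$ contains the ball with index $m$.
\end{proof}

\begin{Lem}\label{Lem:Lipschitz}
The map $\Phi\colon Y\to\cB(X)$ is $13$-Lipschitz.
\end{Lem}

\begin{proof}
Let $y,y'\in Y$, $t:=13\,d(y,y')$ and $x\in\Phi(y')$. By symmetry, it suffices to show that $d(x,\Phi(y))\le t$. For all $n$ we have
\[
d(x,a_n)\le r_n(y')\le r_n(y)+t.
\]
If $y\notin X$, we conclude by Lemma~\ref{Lem:Finite} and Lemma~\ref{Lem:External}(i). If $y\in X$, the inequality reads $d(x,a_n)\le d(y,a_n)+t$, and density gives $d(x,y)\le t$.
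\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Let $s$ be the map from Proposition~\ref{Prop:Selection}. Then $s\circ\Phi\colon Y\to X$ is $13$-Lipschitz by Lemma~\ref{Lem:Lipschitz}, and it fixes every point of $X$ by Lemma~\ref{Lem:Finite}.
\end{proof}

\section{Preduals of $L_1$}\label{Sec:Preduals}

This section contains the proofs of Theorem~\ref{Thm:Preduals} and Corollary~\ref{Cor:Free}. Balls in a complex predual of $L_1$ are not $4$-hyperconvex, so we first reduce the complex case to the real one.

\begin{Lem}\label{Lem:Complex}
Let $X$ be a separable complex predual of $L_1$. Then $X$, viewed as a real space, embeds isometrically into a separable, $4$-hyperconvex Banach space $\tilde X$ as the range of a projection of norm at most $4/\pi$.
\end{Lem}

\begin{proof}
By \cite{NieO}, the space $X$ is the closure of an increasing union of subspaces isometric to $\ell_\infty^{k_n}(\C)$. The $n$-th inclusion $J_n$ is given by a matrix $(t_{ji})$ with $\sum_i|t_{ji}|\le1$ for every $j$. As $J_n$ is isometric, every column contains an entry of modulus one, and this entry is the only non-zero one in its row. Write $t_{ji}=|t_{ji}|\omega_{ji}$ with $\omega_{ji}$ in the unit circle $\mathbb T$.

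Let $V_n$ be the $\ell_\infty$-sum of $k_n$ copies of $C(\mathbb T,\R)$. The formula
\[
(\tilde J_nu)_j(\zeta):=\sum_i|t_{ji}|\,u_i(\zeta\omega_{ji})
\]
defines a linear isometric embedding $\tilde J_n\colon V_n\to V_{n+1}$. Each $V_n$ is $4$-hyperconvex, and hence so is their increasing union. Its completion $\tilde X$ is $4$-hyperconvex by Theorem~\ref{Thm:MP}(ii).

Define $I_n\colon\ell_\infty^{k_n}(\C)\to V_n$ and $P_n\colon V_n\to\ell_\infty^{k_n}(\C)$ by
\[
(I_nx)_i(\zeta):=\operatorname{Re}(\zeta x_i),\qquad (P_nu)_i:=2\int_{\mathbb T}u_i(\zeta)\,\bar\zeta\,d\zeta,
\]
where $d\zeta$ is the normalized Haar measure. Then $I_n$ is isometric, $P_nI_n$ is the identity, and $\|P_n\|\le2\int_{\mathbb T}|\operatorname{Re}\zeta|\,d\zeta=4/\pi$. Furthermore, $\tilde J_nI_n=I_{n+1}J_n$ and $P_{n+1}\tilde J_n=J_nP_n$. Therefore these maps pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Preduals}]
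Real preduals of $L_1$ are $4$-hyperconvex \cite{Lin1}, so Theorem~\ref{Thm:Main} applies. In the complex case, we extend a given map with values in $\tilde X$ and then project onto $X$. The resulting constant is $52/\pi<17$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Free}]
Let $\{B(x_i,r_i)\}_{i=1}^4$ be a compatible family in $\U$. The function $f(x):=\min_i(r_i+d(x,x_i))$ is $1$-Lipschitz and satisfies $f(x)+f(x')\ge d(x,x')$. By the one-point extension property of $\U$, some $z\in\U$ has $d(z,x_i)=f(x_i)\le r_i$ for all $i$. Hence $\U$ is $4$-hyperconvex, and in both cases $X$ is an absolute Lipschitz retract.

We continue as in \cite{DutF}. The space $X$ embeds bi-Lipschitzly into $c_0$ by \cite{Aha}. Conversely, $c_0$ embeds into $X$, by the universality of $\U$ or by \cite{Zip}. Since $X$ and $c_0$ are absolute Lipschitz retracts, both images are Lipschitz retracts. Thus each of $\cF(X)$ and $\cF(c_0)$ is isomorphic to a complemented subspace of the other. Moreover, $\cF(c_0)$ is isomorphic to its own countable $\ell_1$-sum \cite{Kau}. Pe\l czy\'nski's decomposition method now gives the isomorphism.
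\end{proof}

The following example is essentially due to Kalton. It rests on his theorem that the quotient map $Q\colon\ell_\infty\to\ell_\infty/c_0$ has no uniformly continuous right inverse on the unit ball \cite{Kal4}.

\begin{Expl}\label{Expl:Nonseparable}
Consider the closed sublattice $V_n:=\{(x/n,Qx):x\in\ell_\infty\}$ of $\ell_\infty\oplus_\infty\ell_\infty/c_0$. Suppose that $\rho$ is a $\lambda$-Lipschitz retraction onto $V_n$, where $n\ge2\lambda+2$, and write $\rho(0,\xi)=(g(\xi)/n,Qg(\xi))$. Then $g$ is Lipschitz and $g(0)=0$. As $d((0,\xi),V_n)\le\|\xi\|/n$, the map $e(\xi):=\xi-Qg(\xi)$ satisfies $\|e(\xi)\|\le\|\xi\|/2$. So the series $\sum_{i\ge0}g\circ e^i$, where $e^i$ is the $i$-th iterate, converges uniformly on the unit ball to a uniformly continuous right inverse of $Q$. This is impossible.

It follows that the $c_0$-sum of the spaces $V_n$ is not an absolute Lipschitz retract. Being a closed sublattice of a $C(K)$-space, it is a predual of $L_1$.
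\end{Expl}

\section{A counterexample}\label{Sec:Counter}

The aim of this section is to prove Theorem~\ref{Thm:Counter}. We build an $\cL_\infty$-space $X$ containing $H:=c_0(\ell_2)$ and show that odd Lipschitz maps from $c_0$ to $X/H$ almost vanish somewhere on the unit sphere. An extension of the inclusion of $H$ to $c_0(\ell_\infty)$ will then produce a Lipschitz retraction of $\ell_\infty$ onto $\ell_2$.

We start with the construction from \cite{BouP}. Let $(h_j)_j$ be dense in $H$, and put $X_0:=H$ and $W_0:=\{0\}$. Suppose that $X_{j-1}\supset H$ and a finite dimensional subspace $W_{j-1}\subset X_{j-1}$ are given. Choose a space $E_j=\ell_\infty^{N_j}$, a subspace $A_j\subset E_j$ and a linear bijection $u_j\colon A_j\to W_{j-1}+\R h_j$ with
\[
\tfrac1{14}\|a\|\le\|u_ja\|\le\tfrac1{13}\|a\|.
\]
This is possible because every finite dimensional space embeds almost isometrically into some $\ell_\infty^N$. Define
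\[
X_j:=(X_{j-1}\oplus_1E_j)\big/\{(u_ja,-a):a\in A_j\}.
\]
Since $\|u_j\|\le1$, the canonical map $X_{j-1}\to X_j$ is isometric, and we regard it as an inclusion. Let $w_j\colon E_j\to X_j$ be the other canonical map and put $W_j:=w_j(E_j)$. The definition gives the following:
\begin{enumerate}[(a)]
\item $\|x\|=\inf\{\|x'\|+\|e\|:x=x'+w_je,\ x'\in X_{j-1},\ e\in E_j\}$ for $x\in X_j$;
\item $w_j=u_j$ on $A_j$, and $w_je\in X_{j-1}$ only if $e\in A_j$;
\item $\|w_je\|=\inf_{a\in A_j}(\|u_ja\|+\|e-a\|)$ lies between $\frac1{14}\|e\|$ and $\|e\|$.
\end{enumerate}

Let $X$ be the completion of $\bigcup_jX_j$. By (b), $W_j$ contains $W_{j-1}$ and $h_j$, and $X_j=H+W_j$. So the spaces $W_j$ increase and have dense union. By (c) and the usual perturbation argument, $X$ is a separable $\cL_\infty$-space with $\lambda=15$.

Let $q\colon X\to Z:=X/H$ be the quotient map. We compare $Z$ with an $\ell_1$-sum of finite dimensional spaces. Put
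\[
E:=\Bigl(\bigoplus_jE_j\Bigr)_{\ell_1},\qquad C:=\Bigl(\bigoplus_jE_j/A_j\Bigr)_{\ell_1}.
\]
Let $S\colon E\to C$ be the quotient map and define $T\colon E\to Z$ by $Te:=\sum_jqw_je_j$. Write $E^{(m)}:=E_1\oplus\dots\oplus E_m$, with $E^{(0)}=\{0\}$.

\begin{Lem}\label{Lem:Close}
Every $z\in Z$ has preimages under $T$ of norm arbitrarily close to $\|z\|$. Moreover, for all $e\in E$,
\begin{equation}\label{Eq:Close}
\bigl|\,\|Te\|-\|Se\|\,\bigr|\le\tfrac16\|e\|.
\end{equation}
\end{Lem}

\begin{proof}
Clearly $\|T\|\le1$. By iterating (a), and since $E^{(m)}$ is finite dimensional, we see that every $z\in q(X_m)$ has a preimage in $E^{(m)}$ of norm $\|z\|$. So $T$ maps the unit ball of $E$ onto a dense subset of the unit ball of $Z$, which implies the first claim. By continuity, it is enough to prove \eqref{Eq:Close} for $e\in E^{(m)}$.

\medskip\noindent\textbf{Step I.} \emph{If $e\in E^{(m)}$ and $Te=0$, then $\|Se\|\le\frac1{12}\|e\|$.}

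\medskip
We use induction on $m$, the case $m=0$ being trivial. From $Te=0$ we get $w_me_m\in X_{m-1}$. By (b), $e_m\in A_m$ and $w_me_m=u_me_m$. Hence there is some $e'\in E^{(m-1)}$ with $Te'=qw_me_m$ and $\|e'\|\le\frac1{13}\|e_m\|$. The vector $e'':=e-e_m+e'$ lies in $E^{(m-1)}$, and we have $Te''=0$ and $\|e''\|\le\|e\|-\frac{12}{13}\|e_m\|$. As $Se=Se''-Se'$, it follows that
\[
\|Se\|\le\tfrac1{12}\bigl(\|e\|-\tfrac{12}{13}\|e_m\|\bigr)+\tfrac1{13}\|e_m\|=\tfrac1{12}\|e\|.
\]

\noindent\textbf{Step II.} Let $e\in E^{(m)}$ be arbitrary. Choose $\bar e\in E^{(m)}$ with $T\bar e=Te$ and $\|\bar e\|=\|Te\|\le\|e\|$. By Step~I,
\[
\|Se\|\le\|\bar e\|+\tfrac1{12}\|e-\bar e\|\le\|Te\|+\tfrac16\|e\|.
\]
Conversely, choose $a\in A_1\oplus\dots\oplus A_m$ with $\|e-a\|=\|Se\|$. Then $\|a\|\le2\|e\|$, and (b) gives $\|Ta\|\le\frac1{13}\|a\|$. Therefore $\|Te\|\le\|Se\|+\frac2{13}\|e\|$.
\end{proof}

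Fix a free ultrafilter $\cU$ on $\N$, and let $[\N]^k$ be the set of all tuples $\bar n=(n_1,\dots,n_k)$ with $n_1<\dots<n_k$. For a bounded function $g\colon[\N]^k\to\R$, put
\[
\Lim g:=\lim_{n_1\to\cU}\cdots\lim_{n_k\to\cU}g(\bar n).
\]
This operation is linear and monotone, and it is not affected by inserting variables on which $g$ does not depend. For a bounded map $y$ from $[\N]^k$ to a Banach space $V$, define
\begin{align*}
\rad(y)&:=\inf_{v\in V}\Lim\|y(\bar n)-v\|,\\
\osc(y)&:=\Lim\|y(n_1,n_3,\dots,n_{2k-1})-y(n_2,n_4,\dots,n_{2k})\|.
\end{align*}
A bound for $\rad$ in terms of $\osc$, uniform in $k$, is a form of Kalton's property $\mathcal Q$ \cite{Kal2}. For the space $C$ such a bound is known, and the idea goes back to Raynaud \cite{Ray}. We include the proof because we need the constant.

\begin{Lem}\label{Lem:Sum}
For every bounded map $y\colon[\N]^k\to C$ there is some $c\in C$ with $\|c\|\le\Lim\|y\|$ and $\Lim\|y-c\|=\frac12\osc(y)$.
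\end{Lem}

\begin{proof}
The summands of $C$ are finite dimensional, so bounded sequences in $C$ have coordinatewise limits along $\cU$. If a bounded sequence $(v_n)_n$ has limit $0$ in this sense, then
\begin{equation}\label{Eq:Additive}
\lim_{n\to\cU}\|v+v_n\|=\|v\|+\lim_{n\to\cU}\|v_n\|\quad\text{for all } v\in C.
\end{equation}
Put $y_k:=y$, and let $y_{i-1}(n_1,\dots,n_{i-1})$ be the coordinatewise limit of $y_i(n_1,\dots,n_i)$ as $n_i\to\cU$. Set $c:=y_0$ and $\Delta_i:=y_i-y_{i-1}$. Then $y=c+\sum_{i=1}^k\Delta_i$, where $\Delta_i$ depends only on $n_1,\dots,n_i$ and has coordinatewise limit $0$ in $n_i$. We apply \eqref{Eq:Additive} to one variable at a time, starting with the last one. With $\sigma:=\sum_i\Lim\|\Delta_i\|$, this yields
\[
\Lim\|y-c\|=\sigma\quad\text{and}\quad\Lim\|y\|=\|c\|+\sigma.
\]
The difference in the definition of $\osc(y)$ is the sum of the $2k$ terms $\Delta_i(n_1,n_3,\dots,n_{2i-1})$ and $-\Delta_i(n_2,n_4,\dots,n_{2i})$. Each of the $2k$ variables is the last variable of exactly one term. The same computation thus gives $\osc(y)=2\sigma$.
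\end{proof}

\begin{Prop}\label{Prop:Concentration}
Every bounded map $y\colon[\N]^k\to Z$ satisfies $\rad(y)\le\osc(y)$.
\end{Prop}

\begin{proof}
Let $r>\rad(y)$ and choose $z\in Z$ with $\Lim\|y-z\|<r$. By Lemma~\ref{Lem:Close}, there is a bounded map $e\colon[\N]^k\to E$ with $Te=y-z$ and $\Lim\|e\|\le r$. Since $\osc(e)\le2r$, inequality \eqref{Eq:Close} gives
\[
\osc(Se)\le\osc(y)+\tfrac r3.
\]
By Lemma~\ref{Lem:Sum}, there is some $c\in C$ with $\|c\|\le r$ and $\Lim\|Se-c\|\le\frac12\osc(y)+\frac r6$. Choose $\bar e\in E$ with $S\bar e=c$ and $\|\bar e\|=\|c\|$. Using \eqref{Eq:Close} once more, we obtain
\[
\rad(y)\le\Lim\|T(e-\bar e)\|\le\Lim\|Se-c\|+\tfrac r3\le\tfrac12\osc(y)+\tfrac r2.
\]
Letting $r\downarrow\rad(y)$ proves the claim.
\end{proof}

In the next proof we use a slowly oscillating vector whose negative is close to a shift of itself. Such vectors also occur in Gowers' work on Lipschitz functions on $c_0$ \cite{Gow}.

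\begin{Prop}\label{Prop:Zeros}
Let $G_1,\dots,G_m\colon c_0\to Z$ be odd Lipschitz maps and let $\eps>0$. Then there are $\varphi\in c_0$ and $l\in\N$ with $\|\varphi\|=\varphi(l)=1$ and $\|G_j(\varphi)\|<\eps$ for all $j$.
\end{Prop}

\begin{proof}
Let $L$ be a common Lipschitz constant. Choose an integer $p\ge1$ with $6mL/p<\eps$ and put $k:=2p^2$. For $i\in\mathbb Z$, define
\[
t(i):=\max\Bigl\{0,\,1-\frac{|i-p^2|}{p^2}\Bigr\}\cos\frac{\pi(i-p^2)}{p}.
\]
Then $|t|\le1$, $t(p^2)=1$, and $t(i)=0$ for $i\le0$ and for $i\ge k$. Moreover,
\begin{equation}\label{Eq:Profile}
|t(i+1)-t(i)|\le\tfrac5p\quad\text{and}\quad|t(i)+t(i-p)|\le\tfrac1p.
\end{equation}
For $\bar n\in[\N]^k$, define $\varphi_{\bar n}\in c_0$ by $\varphi_{\bar n}(l):=t(\#\{i:n_i<l\})$. This vector has norm $1$ and takes the value $1$ at $l=n_{p^2+1}$. Fix $j$ and put $y(\bar n):=G_j(\varphi_{\bar n})$.

For the tuples $(n_1,n_3,\dots,n_{2k-1})$ and $(n_2,n_4,\dots,n_{2k})$, the numbers of entries below any $l$ differ by at most one. By \eqref{Eq:Profile} and Proposition~\ref{Prop:Concentration}, we get
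\[
\rad(y)\le\osc(y)\le5L/p.
\]

Next, let $n_1<\dots<n_{k+p}$, and put $\bar n':=(n_1,\dots,n_k)$ and $\bar n'':=(n_{p+1},\dots,n_{k+p})$. If exactly $i$ of the $k+p$ numbers lie below $l$, then $\varphi_{\bar n'}(l)=t(i)$ and $\varphi_{\bar n''}(l)=t(i-p)$. Hence $\|\varphi_{\bar n'}+\varphi_{\bar n''}\|\le1/p$. As $G_j$ is odd, it follows that $\|y(\bar n')+y(\bar n'')\|\le L/p$. Therefore, for every $z\in Z$,
\[
2\|y(\bar n')\|\le L/p+\|y(\bar n')-z\|+\|y(\bar n'')-z\|.
\]
Applying $\Lim$ and taking the infimum over $z$ gives $2\Lim\|y\|\le L/p+2\rad(y)\le11L/p$. Summing over $j$, we conclude that
\[
\Lim\sum_{j=1}^m\|G_j(\varphi_{\bar n})\|\le6mL/p<\eps.
\]
So $\varphi=\varphi_{\bar n}$ has the required properties for some $\bar n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Counter}]
Suppose that $X$ is an absolute $\lambda$-Lipschitz retract. Regard $\ell_2$ as a linear isometric subspace of $\ell_\infty$, so that $H\subset c_0(\ell_\infty)$. The inclusion $H\to X$ extends to a $\lambda$-Lipschitz map $F\colon c_0(\ell_\infty)\to X$. After replacing $F(x)$ by $\frac12(F(x)-F(-x))$, we may assume that $F$ is odd. For $\varphi\in c_0$ and $v\in\ell_\infty$, write $\varphi\otimes v:=(\varphi(l)v)_l\in c_0(\ell_\infty)$.

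Let $M\subset\ell_\infty$ be finite and let $0<\eps\le1$. We apply Proposition~\ref{Prop:Zeros} to the maps $\varphi\mapsto qF(\varphi\otimes v)$ with $v\in M$. This gives $\varphi$ and $l$ with $\|\varphi\|=\varphi(l)=1$, and vectors $f_v\in H$ with
\[
\|F(\varphi\otimes v)-f_v\|<\eps\quad\text{for all } v\in M.
\]
Put $\rho_{M,\eps}(v):=f_v(l)\in\ell_2$. Since $H$ is isometrically contained in $X$, all $v,v'\in M$ satisfy
\[
\|\rho_{M,\eps}(v)\|\le\lambda\|v\|+\eps,\qquad
\|\rho_{M,\eps}(v)-\rho_{M,\eps}(v')\|\le\lambda\|v-v'\|+2\eps.
\]
If $v\in M\cap\ell_2$, then $F(\varphi\otimes v)=\varphi\otimes v$, and hence $\|\rho_{M,\eps}(v)-v\|\le\eps$.

Take an ultrafilter on the set of pairs $(M,\eps)$ along which $\eps\to0$ and every $v$ eventually belongs to $M$. The pointwise weak limit of the maps $\rho_{M,\eps}$ is a $\lambda$-Lipschitz retraction of $\ell_\infty$ onto $\ell_2$. But a reflexive subspace which is a Lipschitz retract is linearly complemented, see \cite{Lin2} or \cite[Chapter~7]{BenL}, and $\ell_2$ is not complemented in $\ell_\infty$. This contradiction proves the first assertion.

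Finally, $X^{**}$ is injective \cite{LinR} and thus an absolute Lipschitz retract. If $X$ were a Lipschitz retract of $X^{**}$, it would be one as well.
\end{proof}

\appendix
\section{Countable hyperconvexity}

The proof of Theorem~\ref{Thm:Main} uses that every proper initial segment of the enumeration $(a_n)_n$ is small enough for the intersection property to apply. The same happens one cardinal higher.

\begin{Thm}\label{Thm:CH}
Assume the continuum hypothesis. Then every complete, countably hyperconvex metric space $X$ of cardinality at most $2^{\aleph_0}$ is an absolute $13$-Lipschitz retract. In particular, this holds for $\ell_\infty/c_0$.
\end{Thm}

\begin{proof}
Let $\cB(X)$ now consist of the intersections of countable compatible families of balls. Lemma~\ref{Lem:External} holds for countable families, with the same proof. As $\cB(X)$ has at most $2^{\aleph_0}=\aleph_1$ members, we can enumerate it by the countable ordinals. In the recursion of Proposition~\ref{Prop:Selection}, each step then involves only countably many earlier points. So we obtain a $1$-Lipschitz selection $s$ on all of $\cB(X)$.

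Write $X=\{a_\nu:\nu<\omega_1\}$, and define $\delta_\nu$, $r_\nu$ and $\Phi$ as in Section~\ref{Sec:Retracts}. For every $y$, we have $\delta_\nu(y)=\delta(y)$ from some countable ordinal on. The proof of Lemma~\ref{Lem:Finite} therefore shows that $\Phi(y)=\{y\}$ for $y\in X$, and that countably many of the balls suffice to define $\Phi(y)$ for $y\notin X$. The proof of Lemma~\ref{Lem:Lipschitz} is unchanged, and $s\circ\Phi$ is the desired retraction.

It remains to recall why $\ell_\infty/c_0$ is countably hyperconvex. Let $\{B(Qx_i,r_i)\}_{i\ge1}$ be compatible, where $Q$ is the quotient map. Choose $l_1<l_2<\cdots$ such that $|x_i(l)-x_j(l)|\le r_i+r_j+\frac2m$ for $i,j\le m$ and $l\ge l_m$. For $l_m\le l<l_{m+1}$, pick $z(l)\in\R$ with $|z(l)-x_i(l)|\le r_i+\frac1m$ for all $i\le m$, and put $z(l):=0$ for $l<l_1$. Then $z\in\ell_\infty$, and $Qz$ lies in all the balls.
\end{proof}

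\end{document}
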